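\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Sard conjecture for quasianalytic curves}
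\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Sard conjecture of sub-Riemannian geometry in every quasianalytic category. For bracket generating quasianalytic vector fields on an $n$-manifold, the singular curves that start at a given point and have piecewise quasianalytic controls end in a set of Hausdorff dimension at most $n-2$. This bound is optimal. The proof applies to all piecewise smooth singular curves whose lifts have no contact of infinite order, and a polynomial example shows that this condition cannot be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Sard conjecture concerns the endpoint map of a control system; fuller accounts can be found in \cite{Mon}, \cite{Rif} and \cite{ABB}. Let $M$ be a connected manifold of dimension $n\geq 2$. Let $X_1,\dots,X_k$ be vector fields on $M$ that are \emph{bracket generating}, meaning that their iterated brackets span every tangent space. A curve $\gamma\colon[0,1]\to M$ is \emph{horizontal}, with \emph{control} $u\in L^2([0,1];\R^k)$, if
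\[
\gamma'(t)=\sum_{i=1}^k u_i(t)\,X_i(\gamma(t)).
\]
Fix $x_0\in M$. The endpoint map sends $u$ to $\gamma(1)$, where $\gamma(0)=x_0$. It is onto by the Chow--Rashevskii theorem, and its critical points are called \emph{singular curves}. Zhitomirskii and Montgomery conjectured that the endpoints of singular curves form a set of measure zero \cite[\S 10.2]{Mon}. Sard's theorem does not apply, since in infinite dimensions it fails even for cubic polynomials \cite{Kup}.

The conjecture is known for analytic distributions in dimension three \cite{BFPR}, for several families of Lie groups \cite{LMOPV,BV,LLNPR}, and for analytic distributions of corank one under a hypothesis on an associated foliation \cite{BPR}. In general it is false. Lerario, Rizzi and Tiberio recently found a smooth, non-analytic counterexample \cite{LRT3}, and Wang and Zelenko an equiregular one \cite{WZ}. So the problem is now to determine how much regularity of the vector fields and of the curves makes it true. The best result in this direction is again due to Lerario, Rizzi and Tiberio \cite{LRT1} and concerns Carnot groups. They prove the conjecture for piecewise analytic controls whose radius of convergence exceeds a constant depending on the group and on the number of pieces. For piecewise entire controls they bound the Hausdorff dimension of the set of endpoints by $n-1$.

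In this paper we show that quasianalyticity is enough, on any manifold, and we find the optimal dimension.

\begin{thm}\label{T:intro}
Let $\cC$ be a quasianalytic Denjoy--Carleman class, for instance the class of real-analytic functions. Suppose that $M$ and the bracket generating vector fields $X_1,\dots,X_k$ are of class $\cC$, and let $x_0\in M$. Then the endpoints of the singular curves that start at $x_0$ and have controls piecewise of class $\cC$ form a set of Hausdorff dimension at most $n-2$.
\end{thm}

The number and position of the pieces are arbitrary. The value $n-2$ is attained (Example~\ref{X:sharp}). Theorem~\ref{T:intro} is a special case of Theorem~\ref{T:main}, in which the controls are only piecewise smooth and need not lie in any prescribed class. All that is required there is that the lift of the curve to $T^*M$ have no contact of infinite order with a hypersurface that does not contain it. Some such condition is needed, even for polynomial vector fields and very regular controls.

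\begin{thm}\label{T:example}
There are eight bracket generating polynomial vector fields on $\R^9$, linearly independent at each point, and a proper algebraic subset $\Sigma\subset\R^9$ with the following property. For every $\sigma>2$, every point outside $\Sigma$ is the endpoint of a singular curve that starts at the origin and whose control is of Gevrey class $\sigma$.
\end{thm}

\subsection{Outline of the paper}
The proof of Theorem~\ref{T:main} replaces the endpoint map, up to an error $\tau^D$, by about $\tau^{-\kappa}$ maps on a cube of fixed dimension. What makes this work is that $D$ can be taken as large as we like without changing $\kappa$.

\begin{itemize}
\item Section~\ref{S:background} recalls singular curves, quasianalytic classes and the formal theory of irregular singular points, and defines non-flat curves.

\item Section~\ref{S:critical} treats maps on a cube. Following Yomdin \cite{Yom,YC}, we bound their almost critical values by semi-algebraic methods. We write the volume form as a sum of terms $f_0\,df_1\wedge\dots\wedge df_n$ in which two of the $f_i$ are small, and integrate over a semi-algebraic section. The second small factor comes from a Lie bracket and gives the exponent $n-2$.

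\item In Section~\ref{S:foliation} we show that, apart from finitely many times, the lift of a non-flat singular curve runs in a leaf of one of countably many foliations. Foliations of this kind were brought into the subject by Belotto da Silva, Parusi\'nski and Rifford; see \cite{BPR}.

\item Section~\ref{S:arcs} is the core of the paper. Up to time $\tau$ after an exceptional time we replace the control by a Taylor polynomial. From then on the holonomy of the foliation may distort lengths by a factor exponential in a power of $1/\tau$. We show that the relevant part of its graph is nevertheless covered by polynomially many charts with bounded derivatives.

\item Section~\ref{S:proof} assembles the proof of Theorem~\ref{T:main}, and Section~\ref{S:example} proves Theorem~\ref{T:example}.

\item Section~\ref{S:discussion} compares our method with those of \cite{LRT1} and \cite{BPR}, and says what remains open.
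\end{itemize}

\section{Background}\label{S:background}

Manifolds are second countable. The letters $C$ and $c$ stand for positive constants that may change from line to line.

\subsection{Review of singular curves}
In the coordinates $\xi=(x,\lambda)$ on $T^*M$ given by a chart of $M$, put
\[
\theta=\lambda\cdot dx,\qquad \omega=d\theta,\qquad h_i=\lambda\cdot X_i(x).
\]
The Hamiltonian vector field of a function $f$ is $\vec f=(\partial_\lambda f,-\partial_x f)$, so that $\omega(\vec f,\cdot)=-df$. An \emph{abnormal lift} with control $u$ is a curve $\psi=(x,\lambda)$ in $T^*M$, with $\lambda\neq0$, such that
\begin{equation}\label{E:abnormal}
\psi'=\sum_i u_i\,\vec h_i(\psi),\qquad h_1\circ\psi=\dots=h_k\circ\psi=0 .
\end{equation}
A horizontal curve is singular if and only if it is the projection of an abnormal lift with the same control \cite[Chapter 1]{Rif}. Note that $\theta(\psi')=\sum u_ih_i(\psi)=0$. An affine change of time, of either orientation, takes abnormal lifts to abnormal lifts.

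We will use the first variation formula of Hamiltonian mechanics. Let $\xi_b(s)$, $s_0\le s\le s_1$, be a trajectory of a Hamiltonian $\cH(s,\xi,b)$, everything depending smoothly on a parameter $b$. Then, as $1$-forms in $b$,
\begin{equation}\label{E:variation}
d\int_{s_0}^{s_1}\bigl(\theta(\xi_b')-\cH\bigr)\,ds
=\xi_b(s_1)^*\theta-\xi_b(s_0)^*\theta-\Bigl(\int_{s_0}^{s_1}\partial_b\cH\,ds\Bigr)\cdot db .
\end{equation}

\subsection{Review of quasianalytic classes}
Let $1=L_0\le L_1\le\cdots$ be a logarithmically convex sequence with $\sup_{j\ge1}(L_{j+1}/L_j)^{1/j}<\infty$. The associated \emph{Denjoy--Carleman class} $\cC$ consists of the smooth functions on open subsets of Euclidean spaces that satisfy, on each compact set, bounds of the form
\[
|\partial^\alpha f|\le C^{|\alpha|+1}\,|\alpha|!\,L_{|\alpha|}.
\]
It contains the analytic functions and is closed under products, derivatives and composition. The implicit function theorem holds in $\cC$, and solutions of ordinary differential equations of class $\cC$ are of class $\cC$ \cite{Kom1,Kom2,BM}. A function on a closed interval is said to be of class $\cC$ if it has such an extension to a neighborhood.

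The class is \emph{quasianalytic} if a function of class $\cC$ on a connected open set is determined by its Taylor series at one point. By the Denjoy--Carleman theorem this happens exactly when $\sum L_j/((j+1)L_{j+1})=\infty$. The sequence $L_j=1$ gives the analytic functions, and $L_j=(\log(j+e))^j$ gives a strictly larger quasianalytic class. The Gevrey class $\sigma>1$, given by $L_j=j!^{\sigma-1}$, is not quasianalytic.

Until the end of Section~\ref{S:proof} we fix a quasianalytic class $\cC$, and we assume that $M$ and the $X_i$ are of class $\cC$.

\begin{definition}\label{D:nonflat}
A smooth curve $\psi$ in $T^*M$, defined on a compact interval, is \emph{non-flat} if the following holds at every time $t_0$. Whenever $f$ is of class $\cC$ near $\psi(t_0)$ and the Taylor series of $f\circ\psi$ at $t_0$ is zero, $f\circ\psi$ vanishes near $t_0$.

A singular curve is \emph{piecewise non-flat} if it has an abnormal lift $\psi$ such that $[0,1]$ can be cut into finitely many closed intervals, on each of which the control is smooth and $\psi$ is non-flat.
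\end{definition}

\begin{lemma}\label{L:nonflat}
\begin{enumerate}
\item If $\psi$ is non-flat and $f$ is of class $\cC$ near its image, then $f\circ\psi$ either is identically zero or has finite order at every point.
\item A singular curve is piecewise non-flat if its control is piecewise of class $\cC'$, for some quasianalytic class $\cC'\supset\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set of times at which $f\circ\psi$ has zero Taylor series is closed. By the definition it is also open, which gives (1). For (2), on each piece the lift solves the differential equation in \eqref{E:abnormal}, which is of class $\cC'$. So $\psi$ and $f\circ\psi$ are of class $\cC'$.
\end{proof}

\subsection{Review of irregular singular points}
The following is the Hukuhara--Turrittin theorem; see \cite[Chapter 3]{vdPS}.

\begin{thm}\label{T:HT}
Let $\widehat A$ be a square matrix over $\C((t))$. There are an integer $d\geq1$ and an invertible matrix $\widehat T$ over $\C((t^{1/d}))$ such that
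\[
\widehat T^{-1}\widehat A\,\widehat T-\widehat T^{-1}\widehat T'=\Lambda(t)+B_0/t ,
\]
where $B_0$ is constant and $\Lambda$ is diagonal with entries in $\C[t^{-1/d}]$.
\end{thm}

\section{Almost critical values}\label{S:critical}

This section contains the finite-dimensional part of the argument. Its main result is Proposition~\ref{P:sard}. We then introduce the models to which that proposition will be applied.

\subsection{Semi-algebraic sections}
We need to choose a point in each fiber of a projection while keeping control of the degree. Statements of this type are known as definable choice, and quantitative versions are proved in \cite{LRT2}. For open sets there is a short direct argument.

\begin{lemma}\label{L:section}
Let $T=\{q_1>0,\dots,q_s>0\}$ be a bounded subset of $\R^L=\R^n\times\R^{L-n}$, where the $q_i$ are polynomials of degree at most $d$. Let $\pi$ be the projection to $\R^n$. There is an $n$-dimensional submanifold $V\subset T$ such that $\pi(V)=\pi(T)$ and
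\[
\int_V|df_1\wedge\dots\wedge df_n|\le (sd)^L\prod_{i=1}^n 2\sup_T|f_i|
\]
for all polynomials $f_1,\dots,f_n$ of degree at most $d$.
\end{lemma}

\begin{proof}
Write points of $\R^L$ as $(x,z)$ and put $q=q_1\cdots q_s$. Choose a regular value $-v$ of the map $\nabla_z\log q\colon T\to\R^{L-n}$, and let $V$ be its preimage. A non-empty fiber of $T$ over $x$ is bounded and open, and $q$ vanishes on its boundary. Hence $q\,e^{v\cdot z}$ has a maximum in that fiber, and the maximum lies on $V$. So $\pi(V)=\pi(T)$.

In $T$, the manifold $V$ is cut out transversally by the polynomial equations $\nabla_zq+qv=0$. A point of $V$ at which $df_1\wedge\dots\wedge df_n|_V\neq0$ is therefore a nondegenerate solution of the system formed by these equations and $f_i=\text{const}$. This system has at most $(sd)^L$ nondegenerate solutions by B\'ezout's theorem \cite[\S 11.5]{BCR}. The area formula \cite[3.2.5]{Fed} now gives the inequality.
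\end{proof}

\subsection{The basic estimate}
Call a family of smooth maps $[-1,1]^N\to\R^m$ \emph{bounded} if, for each $r$, its members have uniformly bounded $C^r$ norms.

\begin{prop}\label{P:sard}
Fix a bounded family of maps $(F,G)\colon[-1,1]^N\to\R^n\times\R^l$, smooth vector fields $A$ and $B$ on $\R^n$, and numbers $H\geq1$ and $\eta>0$. For a member of the family and $0<\eps<1$, let $Z$ be the set of $x\in\R^n$ for which there are $b$, $\lambda$ and $\nu$ satisfying $|x|,|\lambda|,|\nu|\le H$ and
\begin{gather}
|F(b)-x|\le\eps,\qquad |G(b)|\le\eps,\qquad |\lambda\cdot dF(b)+\nu\cdot dG(b)|\le\eps,\label{E:almost}\\
\lambda\cdot A(x)=\lambda\cdot B(x)=0,\qquad |\lambda\cdot[A,B](x)|\geq 1/H.\label{E:bracket}
\end{gather}
Then $Z$ can be covered by $C\eps^{2-n-\eta}$ balls of radius $\eps$, where $C$ depends neither on $\eps$ nor on the member of the family.
\end{prop}

\begin{proof}
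We may assume that $\eps$ is small. Choose an integer $r>(N+n)/\eta$, and cover the range of $(b,x)$ by at most $C\eps^{-\eta}$ cubes of side $\eps^{1/r}$. Fix one of these cubes, and let $Z'$ be the corresponding part of $Z$. On the cube, $F,G,A,B$ differ from their Taylor polynomials of degree $r$ by $O(\eps)$ in the $C^1$ norm. From now on the four letters denote these polynomials, whose coefficients are bounded. Put
\[
\rho=\lambda\cdot dF(b)+\nu\cdot dG(b)\in\R^N,\quad \alpha=\lambda\cdot A(x),\quad\beta=\lambda\cdot B(x),\quad\delta=\lambda\cdot[A,B](x).
\]
For a large constant $C_0$, let $T$ be the set of $(x,b,\lambda,\nu)$ such that
\[
|x|,|b|,|\lambda|,|\nu|<C_0,\qquad |x-F(b)|,|G(b)|,|\rho|,|\alpha|,|\beta|<C_0\eps,\qquad|\delta|>1/C_0 .
\]
Its projection $\pi(T)$ to the $x$-space contains the $\eps$-neighborhood of $Z'$. We will show that
\begin{equation}\label{E:volume}
\vol\pi(T)\le C\eps^2 .
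\end{equation}
A maximal $\eps$-separated subset of $Z'$ then has at most $C\eps^{2-n}$ points, and the proposition follows.

Let $\Omega=dx_1\wedge\dots\wedge dx_n$. Contract the identity $\omega\wedge\Omega=0$ with $\vec\alpha$ and then with $\vec\beta$. Since $d\alpha(\vec\beta)=-\delta$, we obtain
\begin{equation}\label{E:first}
\delta\,\Omega=d\beta\wedge\iota_A\Omega-d\alpha\wedge\iota_B\Omega-\omega\wedge\iota_B\iota_A\Omega .
\end{equation}
Contracting $\theta\wedge\Omega=0$ in the same way gives
\[
\theta\wedge\iota_A\Omega=\alpha\Omega,\qquad\theta\wedge\iota_B\Omega=\beta\Omega,\qquad
\theta\wedge\iota_B\iota_A\Omega=\beta\,\iota_A\Omega-\alpha\,\iota_B\Omega .
\]
The vector field $Y=|\lambda|^{-2}\sum\lambda_i\partial_{x_i}$ satisfies $\theta(Y)=1$. It is bounded on $T$, because $|\delta|>1/C_0$ keeps $\lambda$ away from $0$. For every form $\Xi$ we have $\Xi=\theta\wedge\iota_Y\Xi+\iota_Y(\theta\wedge\Xi)$. Hence each of $\iota_A\Omega$, $\iota_B\Omega$ and $\iota_B\iota_A\Omega$ is a combination of the forms
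\begin{equation}\label{E:second}
\theta\wedge dx_I,\qquad \alpha\,dx_I,\qquad\beta\,dx_I
\end{equation}
with coefficients that are bounded on $T$. Finally, by the definition of $\rho$,
\begin{align*}
\theta&=\lambda\cdot d(x-F)-\nu\cdot dG+\rho\cdot db,\\
\omega&=\textstyle\sum_i d\lambda_i\wedge d(x_i-F_i)-\sum_j d\nu_j\wedge dG_j+\sum_j d\rho_j\wedge db_j .
\end{align*}

Thus every term of $d\alpha$, $d\beta$ and $\omega$ contains a function that is $O(\eps)$ on $T$, and so does every term of \eqref{E:second}. Substituting in \eqref{E:first} and dividing by $\delta$, we write $\Omega$ on $T$ as a sum of boundedly many terms $f_0\,df_1\wedge\dots\wedge df_n$. In each of them $f_1,\dots,f_n$ are polynomials of bounded degree and
\[
\prod_{i=0}^n\sup_T|f_i|\le C\eps^2 .
\]
With $V$ as in Lemma~\ref{L:section}, we get $\vol\pi(T)\le\int_V|\Omega|\le C\eps^2$. This is \eqref{E:volume}.
\end{proof}

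\subsection{Models}
A model stands in for the endpoint map along part of a curve, with both ends free.

\begin{definition}\label{D:model}
A \emph{model} is a smooth map
\[
\Phi=(F^-,F^+,G)\colon[-1,1]^N\longrightarrow\R^n\times\R^n\times\R^l .
\]
Let $\xi^\pm=(x^\pm,\lambda^\pm)\in T^*\R^n$. We say that $\Phi$ \emph{represents} the pair $(\xi^-,\xi^+)$ \emph{up to $\eps$, with multiplier $\nu\in\R^l$}, if at some point $b$ of the cube
\[
|F^\pm-x^\pm|\le\eps,\qquad|G|\le\eps,\qquad|\lambda^+\cdot dF^+-\lambda^-\cdot dF^-+\nu\cdot dG|\le\eps .
\]
\end{definition}

\begin{lemma}\label{L:compose}
\begin{enumerate}
\item If $(F^-,F^+,G)$ represents $(\xi^-,\xi^+)$ up to $\eps$ with multiplier $\nu$, then $(F^+,F^-,G)$ represents $(\xi^+,\xi^-)$ up to $\eps$ with multiplier $-\nu$.
\item Suppose that $\Phi_1$ represents $(\xi_0,\xi_1)$ and $\Phi_2$ represents $(\xi_1,\xi_2)$ up to $\eps$, with multipliers $\nu_1$ and $\nu_2$. Then the model
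\[
\bigl(F_1^-,\ F_2^+,\ (G_1,G_2,F_1^+-F_2^-)\bigr)
\]
on the product of the two cubes represents $(\xi_0,\xi_2)$ up to $4\eps$, with multiplier $(\nu_1,\nu_2,\lambda_1)$.
\item Given two charts of $M$ and a compact subset of their overlap, there is one model with $l=0$ that represents exactly, that is with $\eps=0$, every pair formed by the two coordinate expressions of a covector over that subset.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear, and (2) follows by adding the two $1$-forms. For (3), let $F^-$ be a linear map onto a large cube. Let $F^+$ be its composite with a smooth map $\R^n\to\R^n$ that agrees with the change of coordinates near the compact set.
\end{proof}

\section{The characteristic foliation along a non-flat lift}\label{S:foliation}

Here we attach a foliation to each non-flat abnormal lift. Only countably many foliations will occur, so that different lifts can later be compared.

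Fix a chart $W\subset\R^n$ of $M$. Let $\cR$ be the $\Q$-algebra of functions on $T^*W$ generated by the $2n$ coordinates and by the partial derivatives of all orders of $h_1,\dots,h_k$. It is countable and closed under derivatives, and its elements are of class $\cC$.

\begin{definition}\label{D:datum}
A \emph{datum} consists of a function $g\in\cR$, functions $H_1,\dots,H_p$ on $\{g\ne0\}$ with $gH_i\in\cR$, and $p$ of the coordinate functions of $T^*W$, written $y=(y_1,\dots,y_p)$. We allow $p=0$.

A closed submanifold $S$ of $\{g\neq0\}$ is \emph{adapted} to the datum if the $H_i$ vanish on $S$ and if, at each point of $S$, the vectors $\vec H_1,\dots,\vec H_p$ form a basis of $\ker(\omega|_S)\subset TS$ with $dy_j(\vec H_i)=\delta_{ij}$.
\end{definition}

There are countably many data. On an adapted submanifold the form $\omega|_S$ is closed and of constant rank, so its kernel is integrable. We call the resulting foliation \emph{characteristic}. A curve $\psi$ in one of its leaves satisfies
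\begin{equation}\label{E:leaf}
\psi'=\sum_{i=1}^p(y_i\circ\psi)'\,\vec H_i(\psi).
\end{equation}

\begin{prop}\label{P:datum}
Let $\psi$ be a non-flat abnormal lift in $T^*W$. There is a datum with $g\circ\psi\not\equiv0$ such that, on every interval where $g\circ\psi$ has no zero, $\psi$ lies in a characteristic leaf of an adapted submanifold.
\end{prop}

\begin{proof}
Let $\fp=\{f\in\cR: f\circ\psi\equiv0\}$. This ideal contains the $h_i$, and it is prime by Lemma~\ref{L:nonflat}(1). Let $m$ be the largest integer for which there are $f_1,\dots,f_m\in\fp$ whose Jacobian matrix has an $m\times m$ minor $J\notin\fp$. Let $S'$ be a component of the manifold $\{f_1=\dots=f_m=0,\ J\neq0\}$ that meets $\psi$.

We claim that every $f\in\fp$ vanishes on $S'$. For each coordinate $\xi_j$ not involved in $J$, let $D_jf$ be the Jacobian determinant of $(f_1,\dots,f_m,f)$ with respect to $\xi_j$ and the coordinates involved in $J$. The vector fields $D_j$ are tangent to $S'$ and span its tangent spaces. They preserve $\fp$, because $m$ is maximal. So the Taylor series of $f|_{S'}$ is zero at a point of $\psi$. Since $S'$ is a connected manifold of class $\cC$, the claim follows.

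Next consider the matrix $P=(df_j(\vec f_i))_{i,j\le m}$. Let $J'\notin\fp$ be a minor of $P$ of the largest possible size, say $m-p$. Minors of larger size lie in $\fp$, so $P$ has rank exactly $m-p$ on $S'\cap\{J'\ne0\}$. Cramer's rule provides row vectors $w^1,\dots,w^p\in\cR^m$ that are independent wherever $J'\neq0$ and satisfy $w^iP\in\fp^m$. The $\omega$-orthogonal of $TS'$ is spanned by the independent vectors $\vec f_j$. Therefore the vector fields
\[
Y_i=\sum_jw^i_j\,\vec f_j\qquad(1\le i\le p)
\]
form a basis of $\ker(\omega|_{S'})$ on $S'\cap\{J'\neq0\}$.

The $Y_i$ are independent at some point of $\psi$. We can thus choose coordinates $y_1,\dots,y_p$ for which the matrix $E=(dy_j(Y_i))_{i,j}$ has determinant $J''\notin\fp$. Put
\[
g=JJ'J''\notin\fp,\qquad H_i=\sum_{j,l}(E^{-1})_{il}\,w^l_j\,f_j .
\]
Where the $f_j$ vanish we have $\vec H_i=\sum_l(E^{-1})_{il}Y_l$. So every component $S$ of $\{f_1=\dots=f_m=0,\ g\neq0\}$ that meets $\psi$ is adapted to this datum.

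On an interval where $g\circ\psi$ has no zero, $\psi$ stays in one such component. The $h_i$ vanish on $S$ by the claim. Hence $\omega(\psi',v)=-\sum u_i\,dh_i(v)=0$ for all $v\in TS$, which says that $\psi$ is tangent to the characteristic foliation.
\end{proof}

\section{Models for arcs}\label{S:arcs}

We now construct models for an arc $\psi\colon[0,1]\to T^*W$ along which $g$ can vanish only at time $0$. The intervals $[\tau,1]$ and $[0,\tau]$ are treated separately. For a continuous vector-valued function $r$ on $[\tau,1]$, write
\[
\|r\|_K=\sup_{\tau\le t\le1}t^{-K}|r(t)| .
\]

\subsection{The linearized equation}
Solutions of a linear equation with an irregular singular point can grow or decay exponentially. The next lemma shows that the inhomogeneous equation can still be solved with only a polynomial loss.

\begin{lemma}\label{L:linear}
Let $A(t)$, $0<t\le1$, be a real square matrix such that $t^jA(t)$ extends smoothly to $[0,1]$ for some $j$. There is $\mu\geq0$ such that, for every sufficiently large $K$, the following holds with some constant $Q$. For each $\tau\in(0,1)$, the operator $\frac d{dt}-A$ on $[\tau,1]$ has a linear right inverse $\cG$ with
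\[
\|\cG r\|_K\le Q\,\|r\|_{K+\mu}.
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{T:HT} to the Laurent series of $A$, and truncate $\widehat T$ at a high order. On some interval $(0,t_1]$ this gives an invertible matrix $T(t)$ such that
\[
|T|,\,|T^{-1}|\le Ct^{-\mu_0},\qquad T^{-1}AT-T^{-1}T'=\Lambda+B(t)/t,\qquad |B|\le\beta ,
\]
for some $\mu_0$ and $\beta$. We use the maximum norm on vectors. Put $K'=K+\mu_0$. The substitution $v=t^{K'}Tw$ turns $v'-Av=r$ into
\begin{equation}\label{E:diag}
tw'=(t\Lambda-K')w+Bw+s,\qquad s=t^{1-K'}T^{-1}r .
\end{equation}
Each $\re(t\Lambda_j)$ has a limit in $[-\infty,\infty]$ as $t\to0$. So if $K$ is large and $t_1$ is then decreased, each function $\re(t\Lambda_j)-K'$ has constant sign on $(0,t_1]$ and has absolute value at least $L=2\beta+1$.

Let $\tau<t_1$, and consider first \eqref{E:diag} on $[\tau,t_1]$ without the term $Bw$. Solve the $j$th equation with $w_j(\tau)=0$ if the sign is negative, and with $w_j(t_1)=0$ if it is positive. Variation of constants bounds $|w_j(t)|$ by
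\[
\int_\tau^t(t'/t)^L\,|s_j(t')|\,\frac{dt'}{t'}\qquad\text{or}\qquad\int_t^{t_1}(t/t')^L\,|s_j(t')|\,\frac{dt'}{t'} ,
\]
and hence by $\sup|s|/L$. Since $\beta/L<1/2$, a Neumann series gives a solution of \eqref{E:diag} that is linear in $s$ and satisfies $\sup|w|\le2\sup|s|$. Therefore $|v(t)|\le Ct^K\|r\|_{K+2\mu_0}$ on $[\tau,t_1]$.

Continue $v$ to $[t_1,1]$, where $A$ is bounded, and take its real part. If $\tau\geq t_1$, solve the initial value problem with $v(\tau)=0$ instead. This proves the lemma with $\mu=2\mu_0$.
\end{proof}

\begin{definition}\label{D:class}
Fix a chart $W$, a datum, a compact set $\cK\subset T^*W$, and positive integers $a$, $K\geq4a$ and $Q$. The corresponding \emph{class of arcs} $\cP$ is the set of abnormal lifts $\psi\colon[0,1]\to\cK$, with smooth control, such that:
\begin{enumerate}
\item $|g(\psi(t))|\geq t^a/Q$ for all $t$;
\item $\psi((0,1])$ lies in a characteristic leaf of an adapted submanifold;
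\item the derivatives of $\psi$ of order at most $K+2a+1$ are bounded by $Q$;
\item for each $\tau\in(0,1)$ the operator $\frac d{dt}-A_\psi$ on $[\tau,1]$, where
\[
A_\psi=\sum_i(y_i\circ\psi)'\,D\vec H_i(\psi),
\]
has a linear right inverse $\cG$ with $\|\cG r\|_K\le Q\|r\|_{2K-4a}$.
\end{enumerate}
The \emph{exponent} of the class is $\kappa(\cP)=2n(K+2a)(K+2a+1)$.
\end{definition}

We take $W$ from a fixed countable atlas and $\cK$ from a fixed exhaustion of $T^*W$. There are then countably many classes.

\begin{lemma}\label{L:cut}
An abnormal lift as in Definition~\ref{D:nonflat} can be cut into finitely many arcs, each of which belongs to some class after an affine change of time, possibly reversing orientation.
\end{lemma}

\begin{proof}
First cut the lift into non-flat pieces with smooth control, each lying over a chart, and apply Proposition~\ref{P:datum}. By Lemma~\ref{L:nonflat}(1), the function $g\circ\psi$ has finitely many zeros on each piece, all of finite order. Cut again so that $g\circ\psi$ vanishes at most at one end of each arc. Parametrize the arc by $[0,1]$ with that end at $0$.

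Conditions (1) and (2) now hold for suitable $a$ and $Q$. The matrix $(g\circ\psi)^3A_\psi$ is smooth on $[0,1]$, so Lemma~\ref{L:linear} applies to $A_\psi$. Choosing $K\geq\mu+4a$ large, and then increasing $Q$, gives (3) and (4).
\end{proof}

\subsection{Away from the exceptional time}
The arcs of a class may form an infinite-dimensional family, because they can move freely along the leaves. We remove this freedom by sliding each arc, within its leaf, until its $y$-coordinates agree with those of a nearby reference arc. All the arcs so obtained solve a single differential equation. Its solutions near the reference arc are then parametrized by the method of Lyapunov and Perron.

\begin{prop}\label{P:far}
Let $\cP$ be a class of arcs. There are a bounded family of models and a constant $C$ with the following property. For every $\tau\in(0,1)$ one can choose at most $C\tau^{-\kappa(\cP)}$ members of the family so that each pair $(\psi(\tau),\psi(1))$, $\psi\in\cP$, is represented exactly by one of them, with multiplier $-1$.
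\end{prop}

\begin{proof}
All constants in this proof depend only on $\cP$. Fix $\tau$ and a reference arc $\psi_0\in\cP$. By condition (1) there is $c_1>0$ such that $|g(\xi)|\geq t^a/2Q$ whenever $|\xi-\psi_0(t)|\le c_1t^a$. For such $\xi$ the quotient rule gives
\begin{equation}\label{E:derivs}
|D^jH_i(\xi)|+|D^j\vec H_i(\xi)|\le C_j\,t^{-(j+2)a}\qquad(j\geq0).
\end{equation}

\emph{Step 1: solutions near $\psi_0$.} Consider on $[\tau,1]$ the Hamiltonian equation
\begin{equation}\label{E:reference}
\xi'=\sum_i(y_i\circ\psi_0)'(t)\,\vec H_i(\xi).
\end{equation}
By \eqref{E:leaf}, $\psi_0$ is a solution. For $\xi=\psi_0+\Delta$ the equation reads $\Delta'=A_{\psi_0}\Delta+R(\Delta)$, where $R$ vanishes to second order at $0$.

Regard $R$ as a smooth map on the ball $\|\Delta\|_K<c_1$ of continuous functions, with values in the continuous functions normed by $\|\cdot\|_{2K-4a}$. By \eqref{E:derivs}, its $j$th derivative for $j\geq2$ has norm at most
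\[
C_j\sup_t t^{\,jK-(j+2)a-(2K-4a)}=C_j\sup_tt^{(j-2)(K-a)}\le C_j .
\]
By condition (4), the map $\Psi(\Delta)=\Delta-\cG R(\Delta)$ therefore has uniformly bounded derivatives of each order for the norm $\|\cdot\|_K$. Moreover $\Psi(0)=0$ and $D\Psi(0)$ is the identity.

The inverse function theorem gives $c_2\in(0,c_1/4)$ and a smooth inverse $\Psi^{-1}$ on the ball $\|e\|_K\le c_2$. It has uniformly bounded derivatives of each order and satisfies $\|\Psi^{-1}(e)\|_K\le2\|e\|_K$. We can also arrange that $\|\Psi(\Delta)\|_K\le2\|\Delta\|_K$ and $\Psi^{-1}(\Psi(\Delta))=\Delta$ whenever $\|\Delta\|_K\le c_2/2$.

Now $\psi_0+\Delta$ solves \eqref{E:reference} if and only if $\Psi(\Delta)$ lies in the $2n$-dimensional space $\cN=\ker(\frac d{dt}-A_{\psi_0})$. Choose an Auerbach basis $e_1,\dots,e_{2n}$ of $(\cN,\|\cdot\|_K)$, that is, a basis of unit vectors whose coordinate functionals have norm one. For $b^0\in[-1,1]^{2n}$ set
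\[
\xi_{b^0}=\psi_0+\Psi^{-1}\Bigl(\frac{c_2}{2n}\sum_jb^0_je_j\Bigr).
\]
These curves solve \eqref{E:reference}, and they include every solution $\xi$ with $\|\xi-\psi_0\|_K\le c_2/4n$. Each derivative of $\xi_{b^0}(t)$ of positive order in $b^0$ is $O(t^K)$.

\emph{Step 2: sliding.} For $v\in\R^p$, let $\phi_v^s$ be the flow of $\sum v_i\vec H_i$. By \eqref{E:derivs} there is $c_3>0$ with the following property. If
\[
|\xi-\psi_0(t)|\le c_1t^K/2\qquad\text{and}\qquad\max_i|v_i|\le c_3t^{K+2a},
\]
then $\phi^s_v(\xi)$ is defined for $|s|\le1$ and
\begin{equation}\label{E:slide}
|\phi^s_v(\xi)-\xi|\le C|v|\,t^{-2a}\le c_1t^K/2 .
\end{equation}
In the rescaled variables $t^{-K}(\xi-\psi_0(t))$ and $t^{-K-2a}v$, the vector field has uniformly bounded derivatives of each order, again by \eqref{E:derivs}. The same is then true of its flow.

\emph{Step 3: the model attached to $\psi_0$.} For $b=(b^0,b^-,b^+)\in[-1,1]^{2n+2p}$, put
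\[
v^-=c_3\tau^{K+2a}b^-,\quad v^+=c_3b^+,\quad\xi^-=\phi^1_{v^-}(\xi_{b^0}(\tau)),\quad\xi^+=\phi^1_{v^+}(\xi_{b^0}(1)).
\]
Let $\Gamma_b$ be the path from $\xi^-$ to $\xi^+$ that follows the first flow line backwards, then $\xi_{b^0}$, then the second flow line. Its three parts are trajectories of the Hamiltonians
\[
\cH=-\sum v_i^-H_i,\qquad \cH=\sum(y_i\circ\psi_0)'H_i,\qquad \cH=\sum v_i^+H_i .
\]
Let $F^\pm(b)$ be the base point of $\xi^\pm$, and let
\[
G(b)=\int_{\Gamma_b}(\theta-\cH\,ds).
\]

We check that these models form a bounded family as $\psi_0$ and $\tau$ vary. For $F^\pm$ this follows from Steps 1 and 2. The integrand of $G$ is a combination of the functions $\theta(\vec H_i)-H_i$, which satisfy bounds of the form \eqref{E:derivs}. On the two outer parts the coefficients $v_i^\pm$ carry a factor $t^{K+2a}$, with $t=\tau$ or $t=1$, so all derivatives in $b$ are bounded. On the middle part the integrand vanishes at $b^0=0$. Its derivatives of positive order are sums of terms of size $O(t^{jK-(j+2)a})$ with $j\geq1$, and these are bounded because $K\geq3a$.

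\emph{Step 4: the arcs it represents.} Let $c_4>0$ be small, and suppose that $\psi\in\cP$ satisfies
\begin{equation}\label{E:tube}
|\psi(t)-\psi_0(t)|\le c_4\,t^{K+2a}\qquad(\tau\le t\le1).
\end{equation}
Let $S$ be the adapted submanifold containing $\psi((0,1])$. Put
\[
v(t)=y(\psi_0(t))-y(\psi(t)),\qquad\Theta(t,s)=\phi^s_{v(t)}(\psi(t)),\qquad\widetilde\psi(t)=\Theta(t,1),
\]
for $\tau\le t\le1$ and $0\le s\le1$. The fields $\vec H_i$ are tangent to the characteristic foliation, and $S$ is closed in $\{g\neq0\}$. So the rectangle $\Theta$ lies in the leaf of $\psi$. Since $dy_j(\vec H_i)=\delta_{ij}$ on $S$, we have $y\circ\widetilde\psi=y\circ\psi_0$. By \eqref{E:leaf}, $\widetilde\psi$ solves \eqref{E:reference}.

By \eqref{E:slide}, $\|\widetilde\psi-\psi_0\|_K\le Cc_4$. So for $c_4$ small, $\widetilde\psi=\xi_{b^0}$ for some $b^0$, and there are $b^\pm\in[-1,1]^p$ with $v^-=-v(\tau)$ and $v^+=-v(1)$. At this point $b$ we have $\xi^-=\psi(\tau)$ and $\xi^+=\psi(1)$.

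The path $\Gamma_b$ consists of three sides of the rectangle $\Theta$, the fourth side being $\psi$. The $H_i$ vanish on $\Theta$, and $\Theta^*\omega=0$. Stokes' theorem therefore gives
\[
G(b)=\int_{\Gamma_b}\theta=\int_\tau^1\theta(\psi')\,dt=0 .
\]
Now apply \eqref{E:variation} to the three parts of $\Gamma_b$ and add. The boundary terms at the two junctions cancel. The terms $\partial_b\cH$ are combinations of the $H_i$, so they vanish along $\Gamma_b$. What remains is
\[
\lambda(1)\cdot dF^+(b)-\lambda(\tau)\cdot dF^-(b)-dG(b)=0,
\]
where $\psi=(x,\lambda)$. Thus the model represents $(\psi(\tau),\psi(1))$ exactly, with multiplier $-1$.

\emph{Step 5: counting.} Write $m=K+2a$ and $t_1=c_4/4Q$. Suppose that $\psi,\psi_0\in\cP$ satisfy
\[
|\psi^{(j)}(0)-\psi_0^{(j)}(0)|\le c_4\tau^m/6\quad(0\le j\le m),\qquad\sup|\psi-\psi_0|\le c_4t_1^m .
\]
For $t\geq t_1$, the second inequality gives \eqref{E:tube}. For $\tau\le t\le t_1$, Taylor's formula and condition (3) give
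\[
|\psi(t)-\psi_0(t)|\le c_4\tau^m/2+2Qt^{m+1}\le c_4t^m .
\]
So \eqref{E:tube} holds on all of $[\tau,1]$.

The $m$-jets at $0$ of the arcs in $\cP$ lie in a bounded subset of $\R^{2n(m+1)}$, and $\cP$ is totally bounded in the uniform norm by the Arzel\`a--Ascoli theorem. Hence $\cP$ can be split into at most $C\tau^{-2nm(m+1)}$ sets, in each of which any two arcs satisfy the inequalities above. Choose one reference arc in each set.
\end{proof}

\subsection{Near the exceptional time}
On $[0,\tau]$ we ignore the foliation and use the control itself.

\begin{prop}\label{P:near}
Fix a compact set $\cK\subset T^*W$ and positive integers $D$ and $Q'$. There are a bounded family of models $\Phi_\tau$, $0<\tau<1$, with $l=0$, and a constant $C$ with the following property. If $\psi\colon[0,1]\to\cK$ is an abnormal lift whose control has $C^D$ norm at most $Q'$, then $\Phi_\tau$ represents $(\psi(0),\psi(\tau))$ up to $C\tau^D$.
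\end{prop}

\begin{proof}
Multiply the $X_i$ by a cutoff function equal to $1$ near the projection of $\cK$, so that they become compactly supported smooth fields on $\R^n$. The parameters of $\Phi_\tau$ are a point of $\R^n$ and the coefficients of a polynomial control $\bar u$ of degree less than $D$. They range over a large fixed cube, which we rescale to $[-1,1]^N$. Let $\bar x$ be the horizontal curve with this initial point and this control, and put $F^-=\bar x(0)$ and $F^+=\bar x(\tau)$. These models form a bounded family.

Given $\psi=(x,\lambda)$ with control $u$, take the initial point $x(0)$, and let $\bar u$ be the Taylor polynomial of $u$ at $0$. On $[0,\tau]$ we have $|\bar u-u|\le C\tau^D$, and hence $|\bar x-x|\le C\tau^D$ by Gronwall's inequality. Let $\delta\bar u$ and $\delta\bar x$ be the derivatives of $\bar u$ and $\bar x$ along a unit vector of the parameter space. They are bounded. By \eqref{E:abnormal},
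\[
\frac d{dt}(\lambda\cdot\delta\bar x)=\sum_i\delta\bar u_i\;\lambda\cdot X_i(\bar x)+\sum_i\lambda\cdot\bigl(\bar u_i\,DX_i(\bar x)-u_i\,DX_i(x)\bigr)\delta\bar x .
\]
Since $\lambda\cdot X_i(x)=0$, the right side is $O(\tau^D)$. Integrating over $[0,\tau]$ completes the proof.
\end{proof}

\section{The dimension of the set of endpoints}\label{S:proof}

We can now state and prove the main theorem. By Lemma~\ref{L:nonflat}(2), it contains Theorem~\ref{T:intro}.

\begin{thm}\label{T:main}
Let $M$ and the bracket generating vector fields $X_1,\dots,X_k$ be of quasianalytic class $\cC$, and let $x_0\in M$. The endpoints of the piecewise non-flat singular curves starting at $x_0$ form a set of Hausdorff dimension at most $n-2$.
\end{thm}

\begin{proof}
Let $\psi$ be an abnormal lift of such a curve, as in Definition~\ref{D:nonflat}, and write $\psi(1)=(x,\lambda)$. The covector $\lambda$ annihilates the vectors $X_i(x)$, but not all brackets $[X_{i_1},[X_{i_2},\dots,X_{i_r}]]$ at $x$. Take a shortest one that it does not annihilate, and write it as $[A,B]$ with $A=X_{i_1}$. Then \eqref{E:bracket} holds for some integer $H$, which we also take to bound $|x|$ and $|\lambda|$ in the chart used at the endpoint.

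Cut $\psi$ into arcs by Lemma~\ref{L:cut}, and record the following information:
\begin{itemize}
\item the classes $\cP_1,\dots,\cP_s$ of the arcs, and their orientations;
\item for each junction, a compact set containing it, taken from a fixed exhaustion of the overlap of the two charts;
\item the fields $A$ and $B$, and the integer $H$.
\end{itemize}
There are countably many possible records. Fix one, and let $\mathcal E$ be the set of endpoints of the curves with that record. It is enough to show that $\dim_{\mathrm H}\mathcal E\le n-2$. Put $\kappa=\sum_j\kappa(\cP_j)$.

Let $D$ be any positive integer. The controls of the arcs are smooth, so $\mathcal E$ is the union over $Q'\geq1$ of the subsets $\mathcal E_{Q'}$ reached by curves whose arcs have controls of $C^D$ norm at most $Q'$. Fix $Q'$, and let $\tau$ be small.

Split each arc at its time $\tau$. Apply Propositions~\ref{P:near} and~\ref{P:far} to the two parts, and join all the models together by Lemma~\ref{L:compose}. We obtain at most $C\tau^{-\kappa}$ models $(F^-,F^+,G)$, belonging to a bounded family that does not depend on $\tau$. For each curve under consideration, one of them represents $(\psi(0),\psi(1))$ up to $C\tau^D$. The multipliers are bounded, since all the covectors lie in fixed compact sets.

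All our curves start at $x_0$. So the pair of maps $\bigl(F^+,(G,F^--x_0)\bigr)$ satisfies \eqref{E:almost} at the endpoint, with $\eps=C\tau^D$, if we enlarge the multiplier by the component $-\lambda^-$. We cut off $A$ and $B$ outside a neighborhood of the endpoints, increase $H$ if necessary, and apply Proposition~\ref{P:sard}. For every $\eta>0$, it shows that $\mathcal E_{Q'}$ is covered by at most
\[
C\tau^{-\kappa}\,\eps^{2-n-\eta}\le C'\eps^{-(n-2+\eta+\kappa/D)}
\]
balls of radius $\eps$. Letting $\tau\to0$ and then $\eta\to0$ gives $\dim_{\mathrm H}\mathcal E_{Q'}\le n-2+\kappa/D$.

The same bound holds for the countable union $\mathcal E$. Since $\kappa$ does not depend on $D$, we conclude that $\dim_{\mathrm H}\mathcal E\le n-2$.
\end{proof}

\begin{example}\label{X:sharp}
On $\R^n$, $n\geq3$, with coordinates $(x_1,\dots,x_{n-1},w)$, let $X_2=\partial_{x_2}+x_1^2\,\partial_w$ and $X_i=\partial_{x_i}$ for $i\neq2$. These fields are bracket generating. Every line through the origin in the subspace $\{x_1=w=0\}$ is singular, with constant control and with covector $dw$. So the bound $n-2$ is attained.
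\end{example}

\begin{rem}
For analytic vector fields we take $\cC$ to be the analytic class. By Lemma~\ref{L:nonflat}(2), Theorem~\ref{T:main} then covers all quasianalytic classes of controls at once; the class may change from one curve to another. It also covers curves that are piecewise given by convergent Puiseux series, since these become piecewise analytic after a change of time.
\end{rem}

\section{A polynomial example with Gevrey controls}\label{S:example}

In this section we prove Theorem~\ref{T:example}. We build a characteristic foliation whose holonomy contains a contraction and several translations. A curve can then spell out the digits of an arbitrary point while it spirals into the origin. The use of digit expansions goes back to Kupka \cite{Kup}. The picture of leaves that branch at every scale comes from the modified Hirsch foliation in \cite{BPR}, which lives on an abstract manifold.

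\subsection{The vector fields}
Let $q=2^{-13}$. On $\C\setminus\{0,1,2,3,4\}$, with coordinate $\zeta$, consider the forms
\[
\varphi_0=\frac{\log q}{2\pi i}\,\frac{d\zeta}{\zeta},\qquad
\varphi_1=\frac{a_1\,d\zeta}{\zeta-1}+\frac{a_2\,d\zeta}{\zeta-2},\qquad
\varphi_2=\frac{a_3\,d\zeta}{\zeta-3}+\frac{a_4\,d\zeta}{\zeta-4}.
\]
Let $\ell_j$ be the loop that goes straight from the base point $i$ to the circle $|\zeta-j|=1/4$, once around it counterclockwise, and back. The multivalued function $E=\exp\int_i^\zeta\varphi_0$ is multiplied by $q$ along $\ell_0$ and is unchanged along the other loops. By the residue theorem we can choose the constants $a_j$ so that
\begin{equation}\label{E:periods}
\Bigl(\int_{\ell_j}E\varphi_1,\ \int_{\ell_j}E^2\varphi_2\Bigr)=(1,0),\ (i,0),\ (0,1),\ (0,i)\qquad\text{for }j=1,2,3,4 .
\end{equation}
Write $(I_1,I_2)$ for the corresponding pair of integrals over $\ell_0$.

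On $\C^4$, with coordinates $(s_1,s_2,Z,P)$, put $f=s_2\prod_{j=0}^4(s_1-js_2)$. Where $f\neq0$ we use the coordinates $s_2$ and
\[
\zeta=s_1/s_2,\qquad z=Z/f,\qquad p=f^2P .
\]
Define
\[
\alpha=p\,(dz+z\varphi_0-\varphi_1)-\tfrac12p^2\varphi_2 .
\]
In the original coordinates,
\[
\alpha=P(f\,dZ-Z\,df)+PZf\varphi_0-Pf^2\varphi_1-\tfrac12P^2f^4\varphi_2 .
\]
Each $f\varphi_j$ is a polynomial form on $\C^4$, and hence so is $\alpha$.

Let $x_1,\dots,x_8$ be real coordinates on $\C^4$. On $\R^9=\C^4\times\R$, with last coordinate $w$, set
\[
X_j=\partial_{x_j}+\re\alpha(\partial_{x_j})\,\partial_w\qquad(1\le j\le8).
\]
The brackets of these fields are the coefficients of $\re d\alpha$, and their derivatives of all orders, multiplied by $\partial_w$. Since $\re d\alpha$ is a non-zero polynomial form, the $X_j$ are bracket generating.

A curve is horizontal when $dw=\re\alpha$ along it, and its control is the velocity of its projection to $\C^4$. If that velocity lies in the kernel of $d\alpha$, then $\lambda=dw-\re\alpha$ satisfies \eqref{E:abnormal}, and the curve is singular. The $\varphi_j$ are closed and are all multiples of $d\zeta$, so
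\[
d\alpha=(dp-p\varphi_0)\wedge(dz+z\varphi_0-\varphi_1-p\varphi_2).
\]
Hence a curve with $f\neq0$ and $p\neq0$ is singular if, along it,
\begin{equation}\label{E:system}
dp=p\varphi_0,\qquad d(pz)=p\varphi_1+p^2\varphi_2,\qquad dw=\tfrac12\re(p^2\varphi_2).
\end{equation}
We may prescribe any path of $(\zeta,s_2)$ that avoids $\zeta\in\{0,\dots,4\}$ and $s_2=0$, and then solve \eqref{E:system} for $(p,z,w)$.

\subsection{The curves}
\begin{proof}[Proof of Theorem~\ref{T:example}]
Let $\Sigma=\{fP=0\}$. We join a given point outside $\Sigma$ to the origin by a solution of \eqref{E:system}, and then reverse time. After finitely many segments in the $(\zeta,s_2)$-space we reach a point with $\zeta=i$ and $s_2=1$. Denote its other coordinates by $(p_0,z_0,w_0)$; here $p_0\neq0$.

Let $(A_m)_{m\geq0}$ and $(B_m)_{m\geq0}$ be bounded sequences in $\Z[i]$. At stage $m$, keep $s_2=2^{-m}$ and let $\zeta$ run through the loops
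\[
\ell_1^{\re A_m},\quad\ell_2^{\im A_m},\quad\ell_3^{\re B_m},\quad\ell_4^{\im B_m},\quad\ell_0
\]
in this order. Then keep $\zeta=i$ and decrease $s_2$ linearly to $2^{-m-1}$. Stage $m$ begins with $p=q^mp_0$. By \eqref{E:periods}, the integrals over the whole path are
\[
\int p\varphi_1=p_0\sum_mq^m(A_m+I_1),\qquad\int p^2\varphi_2=p_0^2\sum_mq^{2m}(B_m+I_2).
\]

Both sums can be given any complex value. Indeed, for a target $r_0$, choose $A_m$ with $|r_m-I_1-A_m|\le1$ and put $r_{m+1}=(r_m-I_1-A_m)/q$. The $r_m$ and the $A_m$ are then bounded, and the first sum equals $r_0$. The second sum is treated in the same way. We choose the sequences so that
\[
\int p^2\varphi_2=-2w_0,\qquad\int p\varphi_1=2w_0-p_0z_0 .
\]
By \eqref{E:system}, both $w$ and $pz$ then tend to $0$.

During stage $m$ we therefore have $w=O(q^{2m})$ and $pz=O(q^m)$. Also $|p|$ is comparable to $q^m$, and $|f|$ is comparable to $2^{-6m}$. It follows that $z=O(1)$, that $Z=fz=O(2^{-6m})$, and that
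\[
P=p/f^2=O(2^{-13m}\,2^{12m})=O(2^{-m}).
\]
So all nine coordinates are $O(2^{-m})$, and the path converges to the origin.

It remains to parametrize the path. It is a sequence of arcs $\gamma_j\colon[0,1]\to\R^9$, $j\geq1$, boundedly many for each stage. Along each arc, $(\zeta,s_2)$ follows one of finitely many segments and circles, up to rescaling $s_2$. The estimates above hold equally on a fixed complex neighborhood of $[0,1]$. Thus $\gamma_j$ extends holomorphically to that neighborhood, with a bound $Ce^{-cj}$.

Let $\sigma'=\sigma/2>1$. Choose a function $\chi\colon[0,1]\to[0,1]$ of Gevrey class $\sigma'$ that equals $0$ near $0$ and $1$ near $1$. Traverse $\gamma_j\circ\chi$ in a time interval of length proportional to $j^{-\sigma'}$; these lengths are summable. On the $j$th interval, the $r$th derivative of the resulting curve is at most
\[
e^{-cj}\,C^{r+1}\,r!^{\sigma'}\,j^{\sigma'r}\le e^{-cj/2}\,C_1^{r+1}\,r!^{\sigma}.
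\]
So the curve extends smoothly to the final time, where it reaches the origin, and it is of Gevrey class $\sigma$. The same is true of its control. Equations \eqref{E:abnormal} hold at the final time by continuity. Reversing time gives the required singular curve.
\end{proof}

Along these curves the polynomial $f$ vanishes to infinite order at time $0$ without vanishing identically. This is exactly what Definition~\ref{D:nonflat} excludes.

\section{Comparison with earlier work and open questions}\label{S:discussion}

\subsection{The method of Lerario, Rizzi and Tiberio}
In \cite{LRT1} a control is approximated by polynomials on the whole interval. An error $\eps$ then requires a number of parameters proportional to $\log(1/\eps)$, and the B\'ezout bound becomes a power of $1/\eps$. That power is small enough only if the radius of convergence is large. For a non-analytic class the number of parameters grows faster, and the bound gives nothing. We approximate the control only on intervals that shrink with $\eps$, so the number of parameters stays fixed. The rest of the curve is handled by Proposition~\ref{P:far}.

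\subsection{The method of Belotto da Silva, Parusi\'nski and Rifford}
In \cite{BPR} no regularity is asked of the curves. Instead the characteristic foliation is assumed to be splittable, and the argument uses its invariant transverse volume. This confines the result to curves of minimal rank, a restriction that is automatic in corank one. Theorem~\ref{T:main} makes no assumption on the foliation or on the corank, but it does restrict the curves. Neither result implies the other.

\subsection{What is not proved}
Theorems~\ref{T:intro} and~\ref{T:example} leave a gap. For analytic vector fields, we do not know whether the Sard property holds for controls of Gevrey class $\sigma$ with $1<\sigma\le2$.

We also do not settle the minimizing Sard conjecture \cite{RT} for analytic structures. Theorem~\ref{T:main} shows only that a counterexample would need, for a set of endpoints of positive measure, singular minimizers that are not piecewise non-flat in any parametrization.

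\begin{thebibliography}{99}

\bibitem{ABB} A.~Agrachev, D.~Barilari and U.~Boscain, \emph{A comprehensive introduction to sub-Riemannian geometry}, Cambridge Studies in Advanced Mathematics 181, Cambridge University Press, 2020.

\bibitem{BFPR} A.~Belotto da Silva, A.~Figalli, A.~Parusi\'nski and L.~Rifford, \emph{Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3}, Invent. Math. 229 (2022), 395--448.

\bibitem{BPR} A.~Belotto da Silva, A.~Parusi\'nski and L.~Rifford, \emph{The analytic minimal rank Sard conjecture}, arXiv:2208.01392.

\bibitem{BM} E.~Bierstone and P.~Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. 10 (2004), 1--28.

\bibitem{BV} F.~Boarotto and D.~Vittone, \emph{A dynamical approach to the Sard problem in Carnot groups}, J. Differential Equations 269 (2020), 4998--5033.

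\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Kom1} H.~Komatsu, \emph{The implicit function theorem for ultradifferentiable mappings}, Proc. Japan Acad. Ser. A 55 (1979), 69--72.

\bibitem{Kom2} H.~Komatsu, \emph{Ultradifferentiability of solutions of ordinary differential equations}, Proc. Japan Acad. Ser. A 56 (1980), 137--142.

\bibitem{Kup} I.~Kupka, \emph{Counterexample to the Morse--Sard theorem in the case of infinite-dimensional manifolds}, Proc. Amer. Math. Soc. 16 (1965), 954--957.

\bibitem{LLNPR} E.~Le Donne, A.~Lerario, L.~Nalon, N.~Paddeu and L.~Rizzi, \emph{Sard property for rank 2 polarizations in metabelian Lie groups}, arXiv:2607.12530.

\bibitem{LMOPV} E.~Le Donne, R.~Montgomery, A.~Ottazzi, P.~Pansu and D.~Vittone, \emph{Sard property for the endpoint map on some Carnot groups}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1639--1666.

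\bibitem{LRT1} A.~Lerario, L.~Rizzi and D.~Tiberio, \emph{Sard properties for polynomial maps in infinite dimension}, arXiv:2407.02296.

\bibitem{LRT2} A.~Lerario, L.~Rizzi and D.~Tiberio, \emph{Quantitative approximate definable choices}, preprint, 2024.

\bibitem{LRT3} A.~Lerario, L.~Rizzi and D.~Tiberio, \emph{A sub-Riemannian endpoint map with no regular values}, arXiv:2609.05991.

\bibitem{Mon} R.~Montgomery, \emph{A tour of subriemannian geometries, their geodesics and applications}, Mathematical Surveys and Monographs 91, American Mathematical Society, 2002.

\bibitem{vdPS} M.~van der Put and M.~Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\bibitem{Rif} L.~Rifford, \emph{Sub-Riemannian geometry and optimal transport}, Springer, 2014.

\bibitem{RT} L.~Rifford and E.~Tr\'elat, \emph{Morse--Sard type results in sub-Riemannian geometry}, Math. Ann. 332 (2005), 145--159.

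\bibitem{WZ} B.~Wang and I.~Zelenko, \emph{An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps}, arXiv:2610.24080.

\bibitem{Yom} Y.~Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\bibitem{YC} Y.~Yomdin and G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Mathematics 1834, Springer, 2004.

\end{thebibliography}

\end{document}
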